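# Recurrence of the aperiodic Lorentz gas with arbitrary horizon

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a two-dimensional Lorentz gas with non-degenerate geometry and no arbitrarily large empty discs is always recurrent and ergodic. No periodicity, randomness or bound on the free path is assumed. The proof rests on a universal estimate: in every such gas, flights longer than $t$ have density $O(t^{-2})$.

## 1. Introduction

A Lorentz gas is the billiard played by a point particle outside an infinite family of disjoint, compact, strictly convex scatterers $\mathcal O_\alpha\subset\mathbb R^2$. We call it a *Delone gas* if the boundaries are $C^3$ and, for some positive constants,

$$k_m\le \mathcal K\le k_M,\qquad |d\mathcal K/dr|\le k_D, \tag{1.1}$$

$$\operatorname{dist}(\mathcal O_\alpha,\mathcal O_\beta)\ge\tau_m\quad(\alpha\neq\beta), \tag{1.2}$$

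$$\text{every disc of radius } d_0 \text{ contains a scatterer.} \tag{1.3}$$

Here $\mathcal K$ is the curvature and $r$ the arclength. Small equal discs centred on any Delone set, such as the vertices of a Penrose tiling, form a Delone gas. The horizon is *finite* if the free path $\tau$ is bounded. This implies (1.3) but is much stronger: it fails for small discs on a lattice.

The invariant measure is infinite, so recurrence has to be proved. For periodic gases this was done by Schmidt [Sc] and Conze [Co] with finite horizon, and by Szász and Varjú [SV] with infinite horizon. These proofs use limit theorems on a compact quotient, which an aperiodic gas does not have.

For aperiodic gases with finite horizon, Lenci [L1] showed that recurrence implies ergodicity, and that finite modifications of periodic gases are recurrent. He later proved recurrence to be Baire-typical and conjectured that it is almost sure [L2]. A recent paper still describes the problem as largely open [CL]. Less is known when $\tau$ is unbounded. Lenci and Troubetzkoy [LT] constructed a dense family of recurrent ergodic examples, none of which has a collision-free line. Szász [Sz] conjectured recurrence for local perturbations of a periodic gas with infinite horizon, and reports that Lenci has a proof.

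We show that neither the arrangement of the scatterers nor the horizon matters.

**Theorem 1.1.** *Every Delone gas is recurrent and ergodic.*

Some condition like (1.3) is needed, since a gas that fills only a half-plane is not recurrent. One might also fear that a clever arrangement, with many long corridors, could let the particle escape. The next result rules this out. Here $\mu$ is the invariant measure and $q(x)$ the position.

**Theorem 1.2.** *For every Delone gas there is a $C$ such that, for all $P\in\mathbb R^2$ and $t\ge1$,*

$$\mu\{x: q(x)\in B(P,t),\ \tau(x)\ge t\}\le C .$$

Since $B(P,t)$ carries measure of order $t^2$, the free path has tail $O(t^{-2})$. Periodic gases with corridors attain this order [Bl]. For lattices, bounds of this kind go back to [BGW].

This tail is critical. It makes the variance of a flight diverge logarithmically, so that, in electrical terms, the $j$-th dyadic annulus has resistance of order $1/j$. The series $\sum 1/j$ diverges, but the proof cannot afford to lose a power of a logarithm. We therefore extract an exact Markov chain from the billiard and estimate its capacities up to constants.

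Several ideas are borrowed. Homogeneity strips and growth lemmas come from [BSC, CM, CZ], and the chains of Section 6 follow Sinai and Chernov [SC]. We prove the versions we need, because the published ones assume a compact table or restrict the long flights. The random ranges of Section 5 adapt a device used for chains with long memory [Ka] and for Gibbs measures [OV]. The capacity bound in Section 7 is a sector inequality, as in [Ma, GL]. For random walks with critical jumps, see [Be]. Theorem 1.2 uses the Fourier method of Kaufman's projection theorem [Kf].

Section 2 fixes the notation and Section 3 develops the hyperbolic theory. Section 4 treats long flights. Section 5 builds the Markov chain, Section 6 proves local ergodicity in a quantitative form, and Section 7 proves Theorem 1.1.

## 2. Preliminaries

The phase space $\mathcal M$ consists of the outgoing unit vectors based on the scatterers. As in [L1], its coordinates are the clockwise arclength $r$ and the angle $\varphi\in[0,\pi]$ from the clockwise tangent. We write $s=\sin\varphi$, and $d$ for the distance in these coordinates. The billiard map $T$ preserves $d\mu=s\,dr\,d\varphi$.

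The *flight* of $x$ is the segment from $q(x)$ to $q(Tx)$. The map $I(r,\varphi)=(r,\pi-\varphi)$ conjugates $T$ to $T^{-1}$, and $\bar x=ITx$ is the flight of $x$ run backwards. A subscript $k$ refers to $T^kx$. A point is *regular* if its orbit is defined at all times and has no tangential or perpendicular collision.

**Definition 2.1.** The gas is *recurrent* if almost every point of every measurable set returns to that set. It is *ergodic* if every invariant set is null or has null complement.

Constants $C,c>0$ depend on (1.1)–(1.3) and on parameters already fixed, but never on the location in the gas.

The *letter* $a$ of a point is its scatterer together with the sign of $\cos\varphi$. The points with letter $a$ form $\mathcal M_a$, and $\bar a$ is the letter with the opposite sign.

**Lemma 2.2.** *There is a $\theta_0<1$ with the following property. If two orbits have the same letters at the times $i\le k\le j$, their distance at time $k$ is at most $C\theta_0^{\min(k-i,\,j-k)}$. If $i<j$ and they have the same positions at times $i$ and $j$, they coincide. They also coincide if $i=-\infty$ and they have the same position at time $j$.*

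*Proof.* Let $v_k$ be the outgoing velocity, and let $\Delta$ denote the difference between the two orbits. Put $A_k=\langle\Delta v_k,\Delta q_k\rangle$ and $B_k=\langle\Delta v_{k-1},\Delta q_k\rangle$. Then

$$B_{k+1}-A_k=\tfrac12(\tau_k+\tau_k')|\Delta v_k|^2\ge\tau_m|\Delta v_k|^2,\qquad A_k\ge B_k . \tag{2.1}$$

The second inequality follows from convexity, because $v_k-v_{k-1}$ is a positive multiple of the outer normal. Only the equality of the scatterers is used here.

The angle from $v_{k-1}$ to $v_k$ is $2\varphi_k$. So, when the letters agree, the distance at time $k$ is at most $C(|\Delta v_k|+|\Delta v_{k-1}|)$. Hence $|A_k|\le C(A_{k+1}-A_{k-1})$.

Thus a positive $A_k$ grows exponentially in the future, and a negative one grows exponentially in the past. As $|A_k|\le C$, the first claim follows. In the other two cases $B_j=0$, and either $A_i=0$ or no $A_k$ can be negative. Then (2.1) forces $\Delta v_{j-1}=0$. Q.E.D.

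Consider a family of rays parametrized by their direction angle $\omega$. Let $R\ge0$ be the radius of curvature of the orthogonal wave front at the base point. With primes denoting the next collision, the mirror equation [CM, Ch. 3] reads

$$\Big|\frac{d\omega'}{d\omega}\Big|=J:=1+\frac{2\mathcal K'(\tau+R)}{s'},\qquad R'=\frac{\tau+R}{J}. \tag{2.2}$$

So $J\ge\Lambda:=1+2k_m\tau_m$, $J\ge c\tau/s'$, and $cs'\le R'\le s'/2\mathcal K'$. The image is a decreasing curve in $\mathcal M$, with slope between $-C$ and $-k_m$, on which $|d\varphi|\le|d\omega|\le2|d\varphi|$.

Take two flights between the same scatterers, at distance $d$ on departure and $d'$ on arrival. Differentiating (2.2) gives

$$|\Delta R'|\le\Lambda^{-2}|\Delta R|+C(d+d'),\qquad|\Delta\log J|\le C\big(|\Delta R|+d+d'/s'\big), \tag{2.3}$$

where $s'$ is the smaller of the two values.

A *pencil* is an interval of rays from one point, so that $R=0$. Vertical segments $\{r=\text{const}\}$ are pencils. A *front* is a pencil or a smooth part of an image of a pencil. Its length $|W|$ is measured in $\omega$. By (2.3), $|dR/d\omega|\le C$ on all fronts. For a pencil based off the scatterers, we only follow the rays that travel at least $\tau_m$.

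For regular $x$, let $R^u(x)$ and $J^u(x)$ be the limits of $R$ and $J$ at time $0$ for the pencil issued at time $-n$, as $n\to\infty$. They exist by (2.3).

By Lemma 2.2, $(r_i,r_j)$ are coordinates on the set of orbits with given letters at the times $i,\dots,j$. In these coordinates $\mu$ has density

$$D_{i,j}=\frac{s_i\,s_j}{R_j\,J_i\cdots J_{j-1}}, \tag{2.4}$$

where $R$ and $J$ refer to the pencil issued at time $i$.

We take $\theta_0\ge1/\Lambda$, and set $\theta=\theta_0^{1/3}$ and $\vartheta=\theta^{1/4}$.

## 3. Hyperbolicity

Let $W$ be a front of length $\delta\le1$, and $\mathbb P$ the normalized length on it. For $L\in\{\tau_m2^i\}$, a scatterer has *range* $L$ if its distance from the source of $W$ lies in $[L,2L)$. We use three elementary facts.

- **(F1)** As $\omega$ varies, the ray moves sideways past a point at distance $L$ ahead at a speed comparable to $L$.
- **(F2)** At most $CL(1+L\delta)$ scatterers of range $L$ come within distance $1$ of the rays.
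- **(F3)** A scatterer contains the disc of radius $1/k_M$ tangent to it at any boundary point.

**Lemma 3.1.** *There is a $\gamma\in(0,1)$ such that $\mathbb P(\tau>L)\le C(L\delta)^{-\gamma}$.*

*Proof.* Let $A$ be a large constant, and take an interval of rays of length $A/L$. By (1.3) there is a scatterer within $d_0$ of the point at distance $L/2$ on the middle ray. By (F1) and (F3), it stops a subinterval of length $c/L$ before distance $L$. So, for a large fixed $K$, one of $K$ equal parts of the interval is stopped entirely. Apply this with $L=AK^n/\delta$, for $n=0,1,\dots$, to the parts that survive. Each step removes a fraction $1/K$. Q.E.D.

Put $\zeta=\gamma/6$. Cut $TW$ at its discontinuities and along the lines $s=j^{-2}$, $j\ge j_0$. Then divide each part longer than $\delta_0$ into equal parts of length between $\delta_0/2$ and $\delta_0$. We call the results *pieces*, and define the pieces of $T^nW$ by iteration.

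A piece $V$ in the $j$-th strip has length at most $Cj^{-3}$. So, by (2.3), $\log J$ varies by at most $C|V|^{1/3}$ on the preimage of any piece $V$. Summing a geometric series, the image of $\mathbb P$ on each piece of $T^nW$ is uniform up to a factor $\exp(C\delta_0^{1/3})$. Set

$$Z_n=\sum_{V\text{ piece of }T^nW}\mathbb P(T^{-n}V)\,|V|^{-\zeta}.$$

**Lemma 3.2.** *One can fix $j_0$, $\delta_0$ and $\theta_1<1$ so that, whenever $\delta\le\delta_0$,*

$$Z_n\le C(\theta_1^n\delta^{-\zeta}+1).$$

*The pieces of $TW$ of range at least $L$ contribute at most $C(L^{-\zeta}+\delta^{\zeta/8})\,\delta^{-\zeta}$ to $Z_1$.*

*Proof.* The final division adds at most a constant to $Z_1$, so consider the pieces $V_i$ before it. Let $p_i$ be their masses and $\Lambda_i$ the infimum of $J$ on their preimages. Since $|V_i|\ge\Lambda_ip_i\delta$, Hölder's inequality shows that any group of pieces contributes at most

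$$\delta^{-\zeta}\Big(\sum p_i\Big)^{1-\zeta}\Big(\sum\Lambda_i^{-1}\Big)^{\zeta}. \tag{3.1}$$

A scatterer of range $L$ is met by an interval of rays of length at most $C/L$. A nearer scatterer that splits this interval hides at least $c/L$ of it. So the rays that hit the scatterer form at most $C$ intervals, and only one if $L\delta$ is small. Each interval gives at most two pieces in each strip.

If a ray hits a scatterer of range $L$ with $s'\ge s$, then all rays within $cs^2/L$ of it meet that scatterer, by (F1) and (F3). Two such rays that hit different scatterers are therefore $cs^2/L$ apart, since otherwise the two scatterers would change order along the intermediate rays. Hence at most $C(1+L\delta/s^2)$ scatterers of range $L$ are hit with $s'\ge s$.

In the $j$-th strip $\Lambda_i\ge cLj^2$. Using also (F2), for $\delta\le j_0^{-6}$,

$$\sum_{\text{range }L}\Lambda_i^{-1}\le\frac CL+C\delta j_0^4+C\sum_j\min\Big\{\frac{1+L\delta}{j^2},\ \delta j^2\Big\}\le\frac CL+C\delta^{1/4}(1+L\delta),$$

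with $C$ independent of $j_0$. By Lemma 3.1, range $L$ has mass at most $C\min\{1,(L\delta)^{-\gamma}\}$. Insert both bounds in (3.1) and sum over the ranges. The sum converges because $\gamma(1-\zeta)>\zeta$, and it gives the second claim.

Among the boundedly many scatterers of range below a fixed $L_0$, at most one is hit with $s'\ge C\sqrt{L_0\delta}$. So these ranges have

$$\sum\Lambda_i^{-1}\le\Lambda^{-1}+C/j_0+C(L_0)\,\delta^{1/4}.$$

Choose $j_0$ and $L_0$ large, and then $\delta_0$ small. Applying these bounds to each piece of $T^nW$ gives $Z_{n+1}\le\theta_1Z_n+C$. Q.E.D.

Longer fronts, such as whole vertical lines, are first divided into parts of length about $\delta_0$.

We measure the distance from the singularities in two ways. In the following definitions, $P$ runs over the scatterers other than the two joined by the flight. The *margin* of $x$ is

$$m(x)=\min\Big\{|\sin2\varphi(x)|,\ |\sin2\varphi(Tx)|,\ 1/\tau(x),\ \inf_P\operatorname{dist}(P,\text{flight})\Big\}.$$

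It satisfies $m(\bar x)=m(x)$. Among flights between two given scatterers it is uniformly Lipschitz in $(x,Tx)$. The second quantity takes into account that stable fronts converge:

$$\sigma(x)=\min\Big\{|\sin2\varphi(x)|,\ \inf_P\frac{\tau(x)\operatorname{dist}(P,\text{flight})}{|P-q(Tx)|}\Big\}\ \ge\ c\,m(x).$$

Let $\sigma_L(x)$ be the last infimum alone, restricted to $|P-q(x)|\ge L$.

**Lemma 3.3.** *For a front in $\mathcal M$, $0<\varepsilon<1$ and $n\ge0$,*

$$\mathbb P(\sigma_L<\varepsilon)\le C(\varepsilon/\delta)^\zeta\,(L^{-\zeta/2}+\varepsilon^{\zeta/2}),\qquad\mathbb P(\sigma<\varepsilon)\le C(\varepsilon/\delta)^\zeta, \tag{3.2}$$

$$\mathbb P(m\circ T^n<\varepsilon)\le C\varepsilon^{\zeta/2}(\theta_1^n\delta^{-\zeta}+1). \tag{3.3}$$

*Proof.* We may assume that $\varepsilon$ is small. Let $P$ witness $\sigma_L<\varepsilon$, with $u\le|P-q(x)|<2u$ and $u$ dyadic. Put $v=|P-q(Tx)|$. The flight passes within $C\varepsilon\min(1,v/u)$ of the scatterer containing $P$.

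Suppose that $v\le\sqrt u$, or that $u$ is below a large constant. By (F1), each scatterer accounts for a set of rays of length at most $C\varepsilon u^{-3/2}$. By (F2), the total length is at most $C\varepsilon u^{-1/2}(1+u\delta)$.

Otherwise there is a multiple $t\in[u,3u]$ of $\sqrt u/2$ such that the scatterer is passed well before distance $t$, while $\tau>t$. Take two such rays with the same $t$ and with their scatterers on the same side. They cannot be between $C\varepsilon/u$ and $c/u$ apart, or one would hit the other's scatterer before distance $t$. So each $t$ accounts for length at most $C(1+u\delta)\varepsilon/u$. There are $C\sqrt u$ values of $t$, so we get the same total as before.

Sum over $u\le\varepsilon^{-3/2}$, and use Lemma 3.1 for larger $u$:

$$\mathbb P(\sigma_L<\varepsilon)\le C\big(\varepsilon\delta^{-1}L^{-1/2}+\varepsilon^{1/4}+(\varepsilon^{3/2}/\delta)^\gamma\big).$$

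This gives the first bound in (3.2). The second follows, because $|\sin2\varphi|<\varepsilon$ on a set of length at most $C\varepsilon$.

If $m(x)<\varepsilon$, then $\tau(x)>\varepsilon^{-1/2}$, or $\sigma(x)<C\varepsilon^{1/2}$, or $|\sin 2\varphi(Tx)|<\varepsilon$. Applying Lemma 3.1 and (3.2) on each piece, and then Lemma 3.2, gives (3.3). Q.E.D.

Vertical lines are invariant under $I$. So on each of them

$$\operatorname{length}\{m\circ T^n<\varepsilon\}\le C\varepsilon^{\zeta/2}\qquad\text{for all }n\in\mathbb Z. \tag{3.4}$$

In particular, almost every point is regular.

Fix a large constant $C_0$. Call $y$ *$\varepsilon$-stable* if $\sigma(T^ky)\ge C_0\varepsilon\Lambda^{-k}$ for all $k\ge0$. Call $x$ *$\varepsilon$-unstable* if $Ix$ is $\varepsilon$-stable.

**Lemma 3.4.** *Let $y$ be $\varepsilon$-stable. The $n$-th preimage of the vertical line through $T^ny$ contains a curve $W^s_n(y)$ extending for length $\varepsilon$ on both sides of $y$. Its points $y'$ have the letters of $y$ at the times $0,\dots,n$, and for $0\le k<n$*

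$$d(T^ky',T^ky)\le C\varepsilon\Lambda^{-k},\qquad m(T^ky')\ge\tfrac12m(T^ky).$$

*As $n\to\infty$ these curves converge to a curve $W^s(y)$ with the same properties for all $k\ge0$.*

*Proof.* The preimages are time-reversed fronts, and we measure their length as such. Move along the curve for as long as it is smooth. Let $e_k$ be the length covered at time $k$, with $e_0\le\varepsilon$. By (2.2), $e_k\le\varepsilon\Lambda^{-k}$ and $e_{k+1}\le Ce_k/\tau_k$.

So $\varphi_k$ moves by at most $e_k$. By interpolation between the endpoints, the point of the $k$-th flight at distance $v$ from its arrival moves by at most $Ce_k(1+v)/\tau_k$. By the definition of $\sigma$, no entry of $m$ can drop by more than half. Hence no singularity is met before $e_0=\varepsilon$.

The curves are uniformly Lipschitz graphs, and the limit is unique by Lemma 2.2. Q.E.D.

We call $W^s(y)$ the *stable leaf* of radius $\varepsilon$. The *unstable leaf* is $W^u(x)=IW^s(Ix)$. Stable leaves increase and unstable leaves decrease, with slopes between $k_m$ and $C$ in modulus. By Lemma 2.2, two leaves of the same kind that meet coincide over their common range of $r$.

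If $W^u(x)$ and $W^s(y)$ cross, at a point interior to both, we call that point $[x,y]$. It has the past letters of $x$, the future letters of $y$, and at least half their margins.

**Lemma 3.5.** *Let $U$ and $S$ be Borel subsets of vertical lines. Suppose that $m(T^kx)\ge\kappa\theta^{|k|}$ for $x\in U$, $k<0$, and that $m(T^ky)\ge\kappa\theta^k$ for $y\in S$, $k\ge0$. For pairs whose leaves cross at $z=[x,y]$, put*

$$\Theta(x,y)=R^u(x)\prod_{k<0}\frac{J^u(T^kx)}{J^u(T^kz)}\prod_{k\ge0}\frac{J_k(y)}{J^u(T^kz)},$$

*where $J_k(y)$ refers to the pencil issued from $y$. The products converge absolutely, and $\Theta\ge c(\kappa)>0$. The image of $\Theta\,d\varphi_x\,d\varphi_y$ under $[\cdot,\cdot]$ is at most $\mu$.*

*If $U\cup S$ has diameter at most $c\kappa$, then all pairs cross, and the image equals the restriction of $\mu$ to $[U,S]$.*

*Proof.* For large $n$, the curves $W^u_n(x)$ and $W^s_n(y)$ meet at a point $z_n$, and $z_n\to z$. Its coordinates are $r_{-n}(x)$ and $r_n(y)$. On the two vertical lines, $s\,d\varphi$ equals $D_{-n,0}\,dr_{-n}$ and $D_{0,n}\,dr_n$ respectively. So $(x,y)\mapsto z_n$ is injective and pulls $\mu$ back to $\Theta_n\,d\varphi_x\,d\varphi_y$, where

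$$\Theta_n=\frac{s(x)\,s(y)\,D_{-n,n}(z_n)}{D_{-n,0}(x)\,D_{0,n}(y)}.$$

Insert (2.4). By (2.3) and Lemma 3.4, the logarithm of the $k$-th ratio of expansion factors is at most $C\kappa^{-1}(\Lambda\theta)^{-|k|}$ in modulus, uniformly in $n$. The ratios of the factors at the times $\pm n$ tend to $1$. So $\Theta_n\to\Theta\ge c(\kappa)$. Fatou's lemma gives the inequality on open sets, and hence on Borel sets.

The hypotheses give leaves of radius comparable to $\kappa$, for $x$, $y$ and also $z$. So in the second case all pairs cross. Moreover $W^u_n(z)$ and $W^s_n(z)$ meet the two vertical lines at points $x_n\to x$ and $y_n\to y$. The same argument, applied to $z\mapsto(x_n,y_n)$, gives the reverse inequality. Q.E.D.

## 4. Free paths

Besides Theorem 1.2, we need to know that long flights do not come in clusters.

**Proposition 4.1.** *For all $P\in\mathbb R^2$, $t\ge1$ and $k\ge1$,*

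$$\mu\{x:q(x)\in B(P,t),\ \tau(x)\ge t,\ \tau(T^kx)\ge t\}\le Ct^{-\zeta/16}.$$

Both results follow from one lemma about lines.

**Lemma 4.2.** *Let $h\ge2d_0$ and $0<\eta\le1$. Let $F\subset[-5h,5h]\times[-1,1]$ be a measurable set of pairs $(y,p)$ such that the segment $\{(u,y+pu):0\le u\le h\}$ enters no scatterer. Suppose that each section $F_y$ has measure at most $\eta/h$ in every interval of length $1/h$. Then $|F|\le C\sqrt\eta$.*

*Proof.* The density of the lines at the point $(u,v)$, and a smoothed version of it, are

$$f(u,v)=\int\mathbf 1_F(v-pu,p)\,dp,\qquad g(u,v)=\frac12\int_Fe^{-|v-y-pu|}\,dy\,dp .$$

The function $f$ vanishes inside the scatterers, while $\log g$ is Lipschitz with an absolute constant.

Tile $\Omega=[0,h]\times[-7h,7h]$ by rectangles with sides between $2d_0$ and $4d_0$. Each contains a scatterer, and on each $g$ is constant up to a bounded factor. Hence $\int_\Omega g^2\le C\int_\Omega(f-g)^2$. Also $\int_\Omega g\ge ch|F|$ and $|\Omega|=14h^2$. By the Cauchy–Schwarz inequality,

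$$|F|^2\le C\int_0^h\!\!\int_{\mathbb R}(f-g)^2\,dv\,du .$$

The Fourier transform of $f$ in $v$ is $\widehat{\mathbf 1}_F(\xi,u\xi)$, and that of $g$ is the same divided by $1+\xi^2$. Plancherel's theorem and the substitution $\lambda=u\xi$ give

$$|F|^2\le C\iint_{|\lambda|\le h|\xi|}|\widehat{\mathbf 1}_F(\xi,\lambda)|^2\min\{1,|\xi|^{-1}\}\,d\xi\,d\lambda .$$

Let $N\ge1$. The region $|\xi|\ge N$ contributes at most $C|F|/N$. In the remaining region $|\lambda|\le hN$. Let $\chi$ be the uniform probability density on $[0,1/(hN)]$, so that $|\hat\chi(\lambda)|\ge c$ there. This region contributes at most

$$C\int\|\mathbf 1_{F_y}*\chi\|_2^2\,dy\le CN\eta\,|F|,$$

because $\mathbf 1_{F_y}*\chi\le N\eta$. Take $N=\eta^{-1/2}$. Q.E.D.

*Proof of Theorem 1.2.* We may take $t$ large and $P=0$. Put $h=t/4$. After a rotation by a multiple of $\pi/2$, a flight in question moves to the right with slope at most $1$ in modulus. It then crosses one of the strips $jh\le u\le(j+1)h$, with $|j|\le4$, entering at a height of modulus at most $5h$.

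Distinct flights crossing a given strip lie on distinct lines. Moreover $\mu$ is the invariant measure on lines, $(1+p^2)^{-3/2}dy\,dp$. So Lemma 4.2 applies with $\eta=1$. Q.E.D.

*Proof of Proposition 4.1.* Make the same reduction. For fixed $y$, the slopes in an interval of length $1/h$ form a pencil of length comparable to $1/h$. By Lemma 3.2, its pieces of range at least $h/4$ contribute at most $Ch^{7\zeta/8}$ to $Z_1$. Their descendants contribute at most $Ch^{7\zeta/8}$ to every later $Z_k$.

By Lemma 3.1, a proportion at most $C(t|V|)^{-\zeta}$ of a piece $V$ has $\tau\ge t$. So Lemma 4.2 applies with $\eta=\min\{1,Ch^{-\zeta/8}\}$. Q.E.D.

## 5. Regeneration

Let $b$ be a large integer, fixed so that the inequalities of this section hold. Define

$$G=\{x:m(T^kx)\ge\vartheta^{|k|+b}\ \ \forall k\},\qquad G'=\{x:m(T^kx)\ge2\theta^{|k|+b}\ \ \forall k\}.$$

The *word* of $x$ is $w(x)=(a_{-b},\dots,a_{b+1})$. The set of *states* is $\mathcal W=w(G)$. It is invariant under the reversal $w(x)\mapsto\bar w=w(\bar x)$.

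The position $P(w)=P(\bar w)$ is the midpoint between the barycentres of the scatterers of $a_0$ and $a_1$. The flights within a state have bounded length, so each unit disc contains boundedly many positions of states. We call a time $n$ *admissible* for $x$ if $T^nx\in G'$ and $w(T^nx)\in\mathcal W$.

**Lemma 5.1.** *For each $w\in\mathcal W$, $\mu\{x\in G':w(x)=w\}\ge c$, where $c$ depends on $b$.*

*Proof.* Take $x\in G$ with word $w$, and let $\Gamma$ be the vertical line through it. The flights $0,\dots,b$ of $x$ have margin at least $\vartheta^{2b}$. So $T^{b+1}\Gamma$ contains a front of length $c\vartheta^{2b}$ around $T^{b+1}x$ whose preimages $y$ have the letters of $x$ up to time $b+1$, and at least half its margins up to time $b$.

By (3.3), the proportion of this front on which $m(T^ky)<4\theta^{k+b}$ for some $k>b$ is at most $C\theta^{\zeta b}\vartheta^{-2\zeta b}\le1/2$. The rest pulls back to a set $S\subset\Gamma$ within $C\Lambda^{-b}$ of $x$, whose length is bounded below in terms of $b$. On $S$ we have $m(T^ky)\ge4\theta^{k+b}$ for all $k\ge0$.

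The past gives a set $U\subset\Gamma$ in the same way. Then $[U,S]\subset G'$ has word $w$, and Lemma 3.5 bounds its measure from below. Q.E.D.

We now give each flight a random range of dependence. Put $g(x)=\big(J^u(x)J^u(\bar x)\big)^{-1/2}$. For $\rho\ge0$ let

$$g_\rho(x)=\inf_y\ g(y)\,\mathbf 1\{m(y)\ge\theta^\rho\},$$

where $y$ runs over the regular points with the letters of $x$ at the times $-\rho,\dots,\rho+1$. Thus $g_\rho$ depends only on those letters, and it increases with $\rho$. By Lemma 2.2 and (2.3), over these $y$ the quantities $m$ and $R^u$ vary by at most $C\theta^{3\rho}$. Using (2.3) once more,

$$g_\rho(x)\ge(1-\theta^\rho)\,g(x)\qquad\text{if }\rho\ge b\text{ and }m(x)\ge2\theta^\rho. \tag{5.1}$$

Adjoin independent uniform variables $\xi_k\in[0,1]$, $k\in\mathbb Z$, and let $\hat\mu$ be the resulting shift-invariant measure. Define

$$\rho_k=\min\{\rho:\ g_\rho(T^kx)\ge(1-\xi_k)\,g(T^kx)\}.$$

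Given $x$, these are independent, and $\rho_k\le\rho$ with probability $(g_\rho/g)(T^kx)$. A time $n$ is a **mark** if $w(T^nx)\in\mathcal W$ and $\rho_k\le|k-n|+b$ for all $k$. The construction is invariant under $(x,(\xi_k))\mapsto(\bar x,(\xi_{-k}))$.

By (5.1), an admissible time is a mark with conditional probability at least $3/4$. Call $n$ *perfect* if both $m(T^kx)$ and $\xi_k$ are at least $\vartheta^{|k-n|+b}$ for all $k$. A perfect time is a mark, and at such a time $T^nx\in G$.

**Lemma 5.2.** *For every $A>0$ and every vertical line, the pairs $(x,\xi)$ on it with no perfect time in $[N,2N]$ have measure at most $C_AN^{-A}$. The same holds for $[-2N,-N]$.*

*Proof.* By reversal it is enough to treat $[N,2N]$. Let $K$ be a large multiple of $\log N$. By (3.4), outside a set of measure $CN^{-A}$, all the conditions with $n\in[N,2N]$ and $|k-n|>K$ hold.

Let $K'$ be a much larger multiple of $\log N$. Put $t_i=N+2iK'$ and $n_i=t_i+K'$. By Lemma 3.2, outside another set of measure $CN^{-A}$, the pieces containing the points $T^{t_i}x$ all have length at least $N^{-(A+1)/\zeta}$.

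Let $E_i$ be the event that one of the conditions with $n=n_i$ and $|k-n_i|\le K$ fails, for some point that lies in the same piece as $x$ at time $t_{i+1}$. This event is determined by that piece and by the $\xi_k$ with $k<t_{i+1}$. The margins of two such points at these times $k$ differ by at most $C\Lambda^{-(K'-K)}$. So on $E_i$ the point $x$ itself violates one of the conditions with the threshold doubled.

Condition on the earlier $\xi_k$ and on the piece at time $t_i$, assumed to have the length above. By (3.3), $E_i$ then has probability at most $C\vartheta^{\zeta b/2}\le1/2$. Off the two exceptional sets, the absence of perfect times implies all the $E_i$. The measure of this remaining event is therefore at most $C2^{-cN/\log N}$. Q.E.D.

**Proposition 5.3.** *Given that $0$ is a mark with word $w$, the past $(a_k,\rho_k)_{k<0}$ and the future $(a_k,\rho_k)_{k>0}$ are independent.*

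*Proof.* We proceed in three steps.

**Step 1:** *The possible itineraries form a product.* A mark at $0$ can only occur on

$$X=\{x:\ w(x)=w,\ \ g_{|k|+b}(T^kx)>0\ \ \forall k\}.$$

The $k$-th condition involves only letters at times $\le b+1$ if $k\le0$, and only letters at times $\ge-b$ if $k\ge0$. It implies $m(T^kx)\ge\theta^{|k|+b}$.

So the points of $X$ have leaves of radius $c\theta^b$, while $X$ has diameter at most $C\theta^{3b}$. Let $U$ and $S$ be the traces of these unstable and stable leaves on a vertical line through $X$. Every point of $[U,S]$ satisfies the conditions that define $X$, so $X=[U,S]$.

**Step 2:** *On $X$, $\mu$ is a product measure times $\prod_k g(T^kz)/g^*_k$, where $g_k^*$ depends only on the past for $k<0$, only on the future for $k>0$, and $g_0^*=1$.* Lemma 3.5 gives this with $1/J^u(z)$ in place of $g(z)$, and the product converges absolutely. The same lemma for $\bar w$, transported by reversal, gives it with $1/J^u(\bar z)$.

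The two product measures obtained are equivalent. So their relative density is a function of the past times a function of the future. Taking the geometric mean of the two formulas proves the claim.

**Step 3:** *Conclusion.* Consider an event $\{\rho_k\in E_k\ \forall k\}$, where $E_k\subset[0,|k|+b]$, with equality for all but finitely many $k$. Given $z\in X$, its probability is $\prod_k\gamma_k/g(T^kz)$. Here $\gamma_k$ is a sum of increments of $\rho\mapsto g_\rho(T^kz)$ over $\rho\le|k|+b$.

Thus $\gamma_k$ depends only on the past for $k<0$ and only on the future for $k>0$, and $\gamma_0$ is constant. When we multiply by the density of Step 2, the factors $g(T^kz)$ cancel. What remains is a function of the past times a function of the future. Q.E.D.

Given a mark at $0$, the conditions with $k\ge0$ for a mark at $n<0$ hold automatically. So the earlier marks and their words are determined by the past. Likewise the later ones are determined by the future. By Lemma 5.2, almost every orbit has infinitely many marks in both directions.

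Hence the words at successive marks form a Markov chain on $\mathcal W$. Put

$$\pi(w)=\hat\mu(0\text{ is a mark with word }w),$$

and let $c(w,w')$ be the part of this measure for which the next mark has word $w'$. The transition probabilities are $c(w,w')/\pi(w)$. Lemma 5.1 shows that $\pi$ is bounded above and below. Invariance and reversal give

$$\sum_{w'}c(w,w')=\sum_{w'}c(w',w)=\pi(w),\qquad c(w,w')=c(\bar w',\bar w). \tag{5.2}$$

## 6. Local ergodicity

The chain is reversible only up to the involution $w\mapsto\bar w$. We show that this defect is controlled by the energy

$$\mathcal E(h)=\frac12\sum_{w,w'}c(w,w')\,\big(h(w')-h(w)\big)^2 .$$

**Proposition 6.1.** *For every $h:\mathcal W\to\mathbb R$,*

$$\sum_w\pi(w)\big(h(w)-h(\bar w)\big)^2\le C\,\mathcal E(h).$$

*If $\mathcal E(h)=0$, then $h$ is constant.*

The proof is a Hopf argument. A scatterer may see infinitely many others, so there can be infinitely many singularity lines. The next two lemmas show that only boundedly many of them matter.

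Call $x$ an *$\ell$-cut* if, for some $k<\ell$, its first $k$ flights have length at most $\ell$, and the next ray first meets a scatterer within distance $\ell$, either tangentially or perpendicularly. Let $\Sigma_\ell$ be the set of $\ell$-cuts.

**Lemma 6.2.** *There is a $C_1\ge1$ with the following property. Given $M\ge1$ and $s_0>0$, there is an $\ell$ such that, for all small $\delta$, the following holds. If a vertical segment of length $\delta$ in $\{|\sin2\varphi|\ge s_0\}$ is at distance at least $C_1M\delta$ from $\Sigma_\ell$, then at least $3/4$ of it consists of $M\delta$-stable points.*

*Proof.* Put $\varepsilon_k=C_0M\delta\Lambda^{-k}$. By (3.2) and Lemma 3.2,

$$\mathbb P(\sigma\circ T^k<\varepsilon_k)\le C\varepsilon_k^\zeta Z_k\le CM^\zeta\Lambda^{-\zeta k}.$$

Fix $N$ so that the sum over $k\ge N$ is at most $1/8$. Now let $k<N$, and let $L$ be large. Below, $o(1)$ refers to $\delta\to0$.

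By Lemma 3.2, the pieces created at step $j+1$ by flights of range at least $L$ contribute at most $C(L^{-\zeta}Z_j+Z_j^{7/8})$ to $Z_{j+1}$. So the points with such a flight before time $k$ contribute at most $CN(L^{-\zeta}+o(1))\delta^{-\zeta}$ to $Z_k$. Those among them with $\sigma\circ T^k<\varepsilon_k$ have probability at most $CNM^\zeta(L^{-\zeta}+o(1))$. Also, by (3.2),

$$\mathbb P(\sigma_L\circ T^k<\varepsilon_k)\le CM^\zeta(L^{-\zeta/2}+o(1)).$$

Fix $L$ so that these probabilities, summed over $k<N$, total less than $1/8$ for small $\delta$.

In the remaining case, the flights before time $k$ have range below $L$. Moreover, either $k\ge1$ and $|\sin2\varphi_k|<\varepsilon_k$, or the $k$-th flight passes within $2\varepsilon_k$ of a scatterer at distance less than $L$. Fronts expand, so moving the initial point vertically by less than $C_1M\delta$ produces a tangential or perpendicular collision at this step or an earlier one. That is an $\ell$-cut with $\ell=N+CL$, which is excluded. Q.E.D.

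**Lemma 6.3.** *The set $\Sigma_\ell\cap\mathcal M_a\cap\{|\sin2\varphi|\ge s_0\}$ is a union of at most $C(\ell,s_0)$ sets, in each of which any two points satisfy $k_m\le\Delta\varphi/\Delta r\le C$.*

*Proof.* Sort the cuts by $k$, by the scatterers met, and by the kind of final collision, including the side of a tangency. Sort them also by the direction of the last ray, up to a small angle, and by the small square in which they lie.

Two cuts of the same sort satisfy $A_k\le-c|\Delta v_k|^2$, in the notation of (2.1). For a tangency, the two lines coincide or meet near the scatterer, ahead of both base points. For a perpendicular collision, $B_{k+1}\le0$ by convexity.

By (2.1), it follows that $A_0\le-c|\Delta v_0|^2$. Within a small square this says that $0\le\Delta\omega/\Delta r\le C$. Finally $d\omega=d\varphi-\mathcal K\,dr$. Q.E.D.

Call $x$ *$\kappa$-tempered* if $m(T^kx)\ge\kappa\theta^{|k|}$ for all $k\in\mathbb Z$. Such a point has leaves of radius $c\kappa$.

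**Lemma 6.4.** *Let $\kappa>0$, and let $\delta$ be small enough, depending only on $\kappa$. Each $\mathcal M_a$ contains at most $C\delta^{-2}$* test sets *with the following properties.*

- *Each lies on a vertical line and has length at least $3\delta/4$.*
- *Each consists of $\varepsilon$-stable points, or of $\varepsilon$-unstable points, for some $\varepsilon\ge\delta$.*
- *Pick any point from each test set and draw its leaf. Then the stable leaves of any two $\kappa$-tempered points of $\mathcal M_a$ are joined by a chain of drawn leaves, each crossing the next.*

*Proof.* Cover $\{|\sin2\varphi|\ge\kappa/4\}$ by a grid of mesh $\delta$, with a vertical segment of length $\delta$ at each node. For $i=1,2$, we shall fix $M_i$ and take $\ell_i$ from Lemma 6.2. A segment at distance at least $C_1M_i\delta$ from $\Sigma_{\ell_i}$ gives a test set of $M_i\delta$-stable points. A segment that far from $I\Sigma_{\ell_i}$ gives a test set of $M_i\delta$-unstable points. We call the leaves *short* for $i=1$ and *long* for $i=2$.

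Let $M_1$ be a large constant. Let $K$ be large in terms of $M_1$ and of the number of sets given by Lemma 6.3 for $\ell_1$. Let $M_2$ be a large multiple of $K$.

Tile $\{|\sin2\varphi|\ge\kappa/3\}$ by squares of side about $K\delta$. A square is a *u-square* if it is at distance at least $2C_1M_2\delta$ from $I\Sigma_{\ell_2}$. It is an *s-square* if it is that far from $\Sigma_{\ell_2}$. A leaf is *central* for a square if it has a point within $K\delta$ of the square and extends for $M_2\delta$ on both sides of that point.

**Step 1:** *Any two unstable leaves that are central for a u-square $Q$ are joined.* Add to them the long unstable leaves drawn from all nodes within $CK\delta$ of $Q$. All these leaves are graphs over the base of $Q$, and they are ordered by height. It is enough to join two consecutive ones, $W\le W'$, that lie between the given two.

The leaf $W$ decreases, and the sets of Lemma 6.3 increase. So, by the choice of $K$, the middle third of $W$ over $Q$ has a point $p$ at distance more than $(C_1M_1+3)\delta$ from $\Sigma_{\ell_1}$.

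The leaf $W'$ passes within $C\delta$ of $p$. Otherwise a grid segment would lie between $W$ and $W'$, and so would its leaf. Hence the short stable leaf drawn next to $p$ crosses both $W$ and $W'$.

The symmetric statement holds for s-squares.

**Step 2:** *Conclusion.* Adjacent squares of the same type share a central leaf. If a u-square is adjacent to an s-square, their central long leaves cross.

A square of neither type is close to both an increasing and a decreasing set from Lemma 6.3. So the number of such squares is bounded independently of $\delta$. The rows and columns that contain none of them form a connected set.

For small $\delta$, the middle half of the stable leaf of a $\kappa$-tempered point meets one of these columns. There it is either central for an s-square, or it crosses a central leaf of a u-square. Q.E.D.

*Proof of Proposition 6.1.* We proceed in three steps.

**Step 1:** *A value for each leaf.* Take $\kappa$ small and $\delta$ as in Lemma 6.4. Let $Y$ be the set of $\kappa'$-tempered points that visit $G$ both at a time in $[n,2n]$ and at a time in $[-2n,-n]$. By (3.4) and Lemma 5.2, we can choose $\kappa'\le\kappa$ and then $n>b+1$ so that $\theta^n\le\kappa'/4$ and $Y$ omits at most $\delta/4$ of each vertical line.

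For $x\in Y$, let $t^+(x)$ and $t^-(x)$ be the first such times, and put $h^\pm(x)=h(w(T^{t^\pm}x))$. If $x,y\in Y$ and $z=[x,y]$, then $t^-(x)$ and $t^+(y)$ are admissible for $z$, with unchanged words. This follows from Lemma 3.4 and $\theta^n\le\kappa'/4$. Therefore

$$\big(h^-(x)-h^+(y)\big)^2\le\Xi(z):=\sum_{i,j}\big(h(w(T^iz))-h(w(T^jz))\big)^2,$$

where the sum is over the admissible times with $|i|,|j|\le2n+1$.

Given $z$, two admissible times are both marks with probability at least $1/2$. Between them there are at most $4n+2$ steps of the chain. All of these are at bounded distance from $q(z)$, because admissibility bounds the flights. By the Cauchy–Schwarz inequality and the invariance of $\hat\mu$,

$$\int_{\mathcal M_a}\Xi\,d\mu\le C\,\mathcal E_a(h). \tag{6.1}$$

Here $\mathcal E_a$ is the part of $\mathcal E$ in which both states lie within a fixed distance of the scatterer of $a$.

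**Step 2:** *A value for each letter.* Let $Y_a$ be the set of $\kappa$-tempered points of $Y\cap\mathcal M_a$. The measure of $\mathcal M_a\setminus Y_a$ is as small as we wish, uniformly in $a$.

Choose $y,y'\in Y_a$ according to $\mu$. Choose one point uniformly from the intersection of each test set with $Y$. Make all choices independently. By Lemma 6.4, $|h^+(y)-h^+(y')|$ is at most the sum of $\Xi^{1/2}$ over all crossing points.

There are boundedly many pairs of leaves. By Lemma 3.5, the law of each crossing point is at most $C\mu$. So, if $H_a$ is the mean of $h^+$ on $Y_a$, then (6.1) gives

$$\int_{Y_a}(h^+-H_a)^2\,d\mu\le C\,\mathcal E_a(h). \tag{6.2}$$

**Step 3:** *Comparison.* Let $w$ be a state with $a_0=a$. For $\kappa$ small, Lemma 5.1 gives a subset of $Y_a$ of measure at least $c$ on which $0$ is admissible with word $w$. There $(h(w)-h^+)^2\le\Xi$. Hence

$$(h(w)-H_a)^2\le C\,\mathcal E_a(h). \tag{6.3}$$

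Next suppose that $\mu(\mathcal M_a\cap T^{-1}\mathcal M_{a'})\ge\eta>0$, and that $\kappa$ is small in terms of $\eta$. On a set of measure $\eta/2$ we have $x\in Y_a$ and $Tx\in Y_{a'}$, and there $(h^+(x)-h^+(Tx))^2\le\Xi(x)$. Hence

$$(H_a-H_{a'})^2\le C\big(\mathcal E_a(h)+\mathcal E_{a'}(h)\big). \tag{6.4}$$

This also links $a$ with $\bar a$. Take the scatterer nearest to that of $a$. Their common perpendicular has bounded length, and stays at distance at least $\tau_m/2$ from all other scatterers. For nearby flights, the cosines of the two collision angles are, up to sign, the partial derivatives of $\tau(r_0,r_1)$. At the perpendicular, the Hessian of $\tau$ is bounded and has determinant at least $k_m^2$. So each of the four combinations of signs occurs on a set of measure at least $c$.

Using (6.3), (6.4) and Lemma 5.1, we can now compare in turn

$$h(w),\quad H_{a_0},\quad H_{a_1},\quad H_{\bar a_1},\quad h(\bar w).$$

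So $(h(w)-h(\bar w))^2$ is bounded by a constant times the energy within a fixed distance of $P(w)$. Summing over $w$ proves the inequality.

Finally let $\mathcal E(h)=0$. A generic segment between two scatterers crosses a finite sequence of scatterers, each joined to the next by a set of flights of positive measure. For $\kappa$ small enough, (6.3) and (6.4) show that $h$ takes the same value on any two given states. Q.E.D.

## 7. Recurrence

We first transfer Theorem 1.2 to the chain, with no loss in the order of magnitude.

**Lemma 7.1.** *For all $P\in\mathbb R^2$ and $t\ge1$,*

$$\sum\big\{c(w,w'):\ P(w)\in B(P,t),\ |P(w')-P(w)|\ge t\big\}\le C .$$

*By (5.2), the same holds with $P(w')\in B(P,t)$.*

*Proof.* We may take $t$ large. Put $\varepsilon=\zeta/100$. An *excursion* is the sequence of flights from a mark up to, but excluding, the next mark. Every flight belongs to exactly one excursion. So the excursions that contain a flight from a set $E$ have measure at most $\mu(E)$.

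By Lemma 5.2, the excursions in question with more than $t^\varepsilon$ flights have measure at most $C_At^{2-\varepsilon A}$. This is bounded if $A$ is large.

For each of the others, consider its initial flights until their total length first exceeds $t/2$. They all start in $B(P,2t)$. The excursions for which one of these has length at least $t/4$ have bounded measure, by Theorem 1.2.

In the remaining case, put $t'=t^{1-2\varepsilon}$. The flights shorter than $t'$ add up to at most $t^{1-\varepsilon}<t/4$. So two of the flights have length at least $t'$, and they are at most $t^\varepsilon$ steps apart. Cover $B(P,2t)$ by $Ct^{4\varepsilon}$ discs of radius $t'$. By Proposition 4.1, these excursions have measure at most $Ct^{5\varepsilon}(t')^{-\zeta/16}\le C$. Q.E.D.

**Lemma 7.2.** *For each state $w_*$ there are finitely supported functions $F$ with $F(w_*)=1$, $F(\bar w)=F(w)$ and $\mathcal E(F)$ arbitrarily small.*

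*Proof.* Let

$$F_n(w)=\min\Big\{1,\ \max\Big\{0,\ 2-\frac{\log_2|P(w)|}{n}\Big\}\Big\}.$$

We claim that $\mathcal E(F_n)$ is bounded. For a pair of states, let $r\le r'$ be the distances of their positions from the origin, and $l$ the distance between the positions.

Consider first the pairs with $l\le r$ and $2^j\le r<2^{j+1}$. By Lemma 7.1, those with $l\ge t$ have total weight at most $C4^j/t^2$, for $1\le t\le2^{j+1}$. Hence $\sum c\,l^2\le C(1+j)4^j$. Also $|\Delta F_n|\le Cl/(2^jn)$, and only $0\le j\le2n$ matters. These pairs contribute at most $Cn^{-2}\sum_{j\le2n}(1+j)\le C$.

For the pairs with $l>r$, we have $r'<2l$ and

$$(\Delta F_n)^2\le|\Delta F_n|\le n^{-1}\,\#\{0\le j\le2n:\ r<2^{j+1},\ r'>2^j\}.$$

The pairs counted by a given $j$ have $r<2^{j+1}$ and $l>2^{j-1}$. By Lemma 7.1 their total weight is bounded. So these pairs also contribute at most $C$.

The gradients of the $F_n$ are thus bounded in $\ell^2(c)$, and they tend to zero pointwise. So they tend to zero weakly. By Mazur's lemma, convex combinations of the $F_n$ with $n$ large have arbitrarily small energy. Q.E.D.

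*Proof of Theorem 1.1.* We proceed in three steps.

**Step 1:** *The chain is recurrent.* Fix $w_*$ and take $F$ as in Lemma 7.2. Let $V$ be a finite set containing the support of $F$. Let $h(w)$ be the probability that the chain started at $w$ reaches $w_*$ before leaving $V$. Let $e$ be $\pi(w_*)$ times the probability that the chain started at $w_*$ leaves $V$ before returning.

The sum $\sum_{w'}c(w,w')(h(w)-h(w'))$ vanishes on $V\setminus\{w_*\}$ and equals $e$ at $w_*$. Multiplying it by $h$, and then by $F$, and summing, we get

$$e=\mathcal E(h)=\sum_{w,w'}c(w,w')\,F(w)\,\big(h(w)-h(w')\big).$$

Write $h=h_++h_-$, with $h_\pm(w)=\frac12(h(w)\pm h(\bar w))$. By the symmetry in (5.2), $\mathcal E(h_+)\le\mathcal E(h)$, and $h_+$ contributes

$$\tfrac12\sum c(w,w')\big(F(w)-F(w')\big)\big(h_+(w)-h_+(w')\big)\le\sqrt{\mathcal E(F)\,\mathcal E(h)}.$$

By the first identity in (5.2) and Proposition 6.1, $h_-$ contributes

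$$\sum c(w,w')\big(F(w')-F(w)\big)\,h_-(w')\le\sqrt{2\mathcal E(F)}\,\Big(\sum_w\pi(w)h_-(w)^2\Big)^{1/2}\le C\sqrt{\mathcal E(F)\,\mathcal E(h)}.$$

Thus $e\le C\mathcal E(F)$, which is arbitrarily small.

The paths that start at $w_*$ and stay in $V$ forever without returning form a wandering set whose forward images lie in a set of finite measure. So they form a null set. Hence the chain returns to $w_*$ almost surely.

**Step 2:** *$T$ is recurrent.* By the last claim of Proposition 6.1, the graph of possible transitions is connected when directions are ignored. As all states are recurrent, the chain is irreducible.

So almost every orbit has infinitely many marks with word $w_*$ in the future and, by reversal, in the past. In particular it visits a fixed set $\mathcal M_a$ of finite measure infinitely often. Maharam's recurrence theorem [A, §1.1] shows that $T$ is recurrent.

**Step 3:** *$T$ is ergodic.* Condition on a mark at $0$ with word $w_*$. By Proposition 5.3, the blocks of letters between successive marks with this word are independent and identically distributed. By Lemma 2.2 they determine $x$.

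A $T$-invariant set therefore defines a shift-invariant event for this sequence of blocks, and that event has probability $0$ or $1$. Since almost every orbit has such marks, the set or its complement is null. Q.E.D.
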